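# Plurisubharmonic functions on strata of Abelian differentials: affineness in low genus, concavity in high genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Tahar constructed a strictly plurisubharmonic function on every projectivized stratum of strictly meromorphic differentials. We extend their theorem, with an exhaustion function, to all holomorphic strata with $\kappa_\mu<12$. We then show that it cannot be extended to all holomorphic strata: in large genus, every plurisubharmonic function on the principal stratum is constant. We deduce that in large genus a component of any projectivized stratum is Stein if and only if it is hyperelliptic. This answers in the negative the question whether holomorphic strata are affine.

## 1. Introduction

Let $\mu=(m_1,\dots,m_n)$ be a tuple of nonzero integers with sum $2g-2$, where $2g-2+n>0$. Let $\mathcal P(\mu)$ be the projectivized stratum of Abelian differentials of type $\mu$, with labelled zeros and poles. Call $\mu$ *holomorphic* if all $m_i>0$, and *meromorphic* otherwise. We write psh for plurisubharmonic, and put
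$$\kappa_\mu=2g-2+n-\sum_{m_i\ne-1}\frac1{m_i+1}.$$

### Previous results

- For meromorphic $\mu$, Chen [Ch19] proved that $\mathcal P(\mu)$ contains no complete curve. Chen and Tahar [CT] constructed a strictly psh function on it.
- For holomorphic $\mu$, Mullane [Mu] proved that there is no complete curve if $\kappa_\mu\le12$.
- Hyperelliptic components are affine. Chen [Ch24] states that the low-genus nonvarying strata and all meromorphic strata are affine.
- Mondello [Mo] bounded the Dolbeault cohomological dimension of holomorphic strata from above. Whether the varying holomorphic strata are affine is listed as open in [CY, §6].

### New results

**Theorem 1.** *Suppose that $\mu$ is holomorphic with $\kappa_\mu<12$, or that $\mu$ is arbitrary and $g\le4$. Then $\mathcal P(\mu)$ is affine. In particular, it carries a real-analytic strictly psh exhaustion function.*

The holomorphic signatures covered are all those of genus at most $5$ except $(1^8)$, together with
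$$(10),\ (9,1),\ (8,2),\ (8,1,1),\ (7,3),\ (6,4),\ (5,5).$$
So the Chen–Tahar theorem holds for these strata in a stronger form. Mullane's conclusion improves to affineness in every one of his cases except $(1^8)$.

**Theorem 2.** *There is a constant $C$ with the following property. Let $\mu$ be holomorphic with*
$$g\ge C\Big(1+\sum_i(m_i-1)\Big),$$
*and let $U$ be a component of $\mathcal P(\mu)$. Then:*

1. *Every psh function on $U$ is constant.*
2. *There is a compact set $K\subset U$ such that no neighbourhood of $K$ carries a strictly psh function.*

In particular, the projectivized principal stratum of large genus has no nonconstant holomorphic function. It is not even quasi-affine.

**Theorem 3.** *There is $g_1$ such that, for every $g\ge g_1$ and every signature $\mu$ of genus $g$, no non-hyperelliptic component of $\mathcal P(\mu)$ has a continuous psh exhaustion function. Hence, for a component of $\mathcal P(\mu)$,*
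$$\text{affine}\iff\text{Stein}\iff\text{hyperelliptic}.$$

For meromorphic $\mu$, Theorem 3 contradicts the statement in [Ch24] that all meromorphic strata are affine. The tautological relations do give an ample class that is trivial on such a stratum. This shows that the stratum is *quasi-affine* and has no complete curves. It does not show affineness, because the corresponding boundary divisor need not be effective; see formula (5). We use no result of [Ch24], and this is why Theorem 1 includes the meromorphic strata of low genus.

Our constants are very large, and we do not compute them. We do not decide whether holomorphic strata of large genus contain complete curves. Theorem 2 shows that global psh functions cannot exclude them in general.

To prove Theorem 2, we construct an effective boundary divisor whose restriction to each boundary component is not pseudoeffective. On vertical components we test it against Teichmüller curves, as in the extremality arguments of [Ch24]. On horizontal components we move the node on a fixed curve and induct on the number of collisions between zeros.

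## 2. The compactification

We use the multi-scale compactification $\overline{\mathcal P}$ of $\mathcal P(\mu)$. The following facts are from [BCGGM], [CMZ, §4] and [CCM].

It is a smooth proper Deligne–Mumford stack with normal crossing boundary and projective coarse space. The boundary consists of the horizontal divisor $D_h$ and the *vertical* divisors $D_\Gamma$. Here $\Gamma$ runs over two-level graphs without horizontal edges. Up to finite covers, a boundary stratum is the product of the projectivized strata of its levels.

An edge $e$ of $\Gamma$ has a prong number $p_e\ge1$, and the differential has orders $p_e-1$ and $-p_e-1$ at its upper and lower ends. Put $\ell_\Gamma=\operatorname{lcm}(p_e)$. If $t$ is a suitable local equation of $D_\Gamma$, the lower level is scaled by $t^{\ell_\Gamma}$, and the node $e$ has smoothing parameter $t^{\ell_\Gamma/p_e}$. The smoothing parameter of a horizontal node is a local equation of the corresponding branch of $D_h$.

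Let $L$ be the tautological line bundle, $\mathbb E$ the Hodge bundle, and $\lambda=c_1(\mathbb E)$. Let $\kappa_1=12\lambda-\delta+\sum\psi_i$. On $\overline{\mathcal M}_{g,n}$ the class $\kappa_1$ is ample [Co], and $\mathbb E$ and the $\psi_i$ are nef.

On the universal curve $\pi$, with sections $P_i$ and lower-level components $X_\Gamma^\perp$, we have
$$\omega_\pi=\pi^*L+\sum m_iP_i+\sum\ell_\Gamma X_\Gamma^\perp .$$
Restrict this to $P_i$, and also multiply it by $\omega_\pi+\sum P_i$ and push forward. This gives the standard relations in the rational Picard group:
$$(m_i+1)\psi_i=L+\sum_{\Gamma:\ i\text{ on the lower level}}\ell_\Gamma D_\Gamma,\tag{1}$$
$$\kappa_1=(2g-2+n)L+\sum_\Gamma\chi_\Gamma\ell_\Gamma D_\Gamma.\tag{2}$$
Here $\chi_\Gamma$ is the sum of $2g_v-2+\operatorname{val}(v)$ over the lower vertices. Since $\delta=D_h+\sum_\Gamma\sum_e(\ell_\Gamma/p_e)D_\Gamma$, we obtain
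$$12\lambda+\sum_{m_i=-1}\psi_i=\kappa_\mu L+D_h+\sum_\Gamma\kappa_\Gamma^\perp\ell_\Gamma D_\Gamma.\tag{3}$$
In this formula $\kappa_\Gamma^\perp=\kappa_\mu-\kappa_\Gamma^\top$, and $\kappa_\Gamma^\top$ is the sum of the numbers $\kappa_{\mu_v}$ for the signatures $\mu_v$ of the top vertices. Marked points of order zero do not affect $\kappa_{\mu_v}$.

We need two elementary estimates for holomorphic $\mu$. First, merging zeros of orders $a,b\ge1$ lowers $\kappa_\mu$ by
$$1-\frac1{a+1}-\frac1{b+1}+\frac1{a+b+1}\ge\frac13.\tag{4}$$
In particular $\kappa_\mu\le3g-3$.

Second, $\kappa_\Gamma^\perp>0$. A lower vertex with $z$ marked zeros and $s\ge1$ edges contributes at least $2g_v-2+s+z/2+\sum_e1/p_e$. This is positive, because $z\ge2$ when $g_v=0$ and $s=1$.

Finally, let $Q$ be the set of poles and put $\mathbb F=\pi_*\omega_\pi(\sum_{q\in Q}|m_q|P_q)$ on $\overline{\mathcal M}_{g,n}$. The line $L\subset\mathbb F$ defines a morphism from $\overline{\mathcal P}$ to the bundle of lines $\mathbb P\mathbb F$, which is injective on $\mathcal P(\mu)$. Fix a small rational $\varepsilon_0>0$ such that
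$$A=\kappa_1-\varepsilon_0L$$
is ample on $\mathbb P\mathbb F$.

## 3. Proof of Theorem 1

The idea of using the nefness of $\mathbb E/L$ is Mullane's [Mu].

The class $\Pi=-\sum_{q\in Q}(m_q+1)\psi_q$ is nef. The bundle $\mathbb F$ has a filtration whose quotients are $\mathbb E$, a trivial bundle, and line bundles of class $-j\psi_q$ with $1\le j<|m_q|$. So $\mathbb F\otimes\Pi$ is nef, and so is its quotient $(\mathbb F/L)\otimes\Pi$. Taking determinants, $12(\lambda-L)+c\Pi$ is nef on $\mathbb P\mathbb F$ for all large $c$.

For each marked zero $p$ put
$$A_p=12(\lambda-L)+c\Pi+\sum_{m_q=-1}\psi_q+a(m_p+1)\psi_p+\varepsilon A,$$
where
$$a=12-\kappa_\mu+c|Q|-\varepsilon(2g-2+n-\varepsilon_0).$$
Take $c$ large and then $\varepsilon>0$ small, both rational. Under our hypotheses $a>0$, so $A_p$ is ample on $\mathbb P\mathbb F$.

Expand $A_p$ on $\overline{\mathcal P}$ using (1)–(3). The coefficient of $L$ vanishes, so $A_p$ is $\mathbb Q$-linearly equivalent to a boundary divisor $B_p$. The coefficient of $D_h$ in $B_p$ is $1$. If $p$ is on the lower level of $\Gamma$, the coefficient of $\ell_\Gamma D_\Gamma$ is
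$$12-\kappa_\Gamma^\top+c\cdot\#\{\text{marked poles on the top level}\}+O(\varepsilon).\tag{5}$$
This is positive if some pole is on top. Otherwise the top level is holomorphic. Then either $\kappa^\top_\Gamma<\kappa_\mu<12$, or $g\le4$ and $\kappa_\Gamma^\top\le\sum_v(3g_v-3)\le9$. So (5) is always positive.

Choose $m$ so that every $mA_p$ is very ample on the coarse space of $\mathbb P\mathbb F$ and $mA_p\sim mB_p$ on $\overline{\mathcal P}$. Sections of $mA_p$ then give regular functions on $\mathcal P(\mu)$. Taking bases for all $p$ gives an injective morphism $\Phi:\mathcal P(\mu)\to\mathbb C^N$ of coarse spaces.

Let $b$ be a boundary point. By stability, its lowest level contains a marked zero $p$. Every boundary component through $b$ then has positive coefficient in $B_p$. A section of $mA_p$ that does not vanish at $b$ therefore gives a function tending to infinity at $b$. Thus $\Phi$ is proper, hence finite, and $\mathcal P(\mu)$ is affine.

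The squared norm in a closed affine embedding is the required exhaustion. ∎

## 4. A criterion for concavity

We use the following theorem of Yang [Ya, Theorem 1.5]. *If a line bundle on a projective manifold is not pseudoeffective, it has a smooth Hermitian metric whose curvature has a negative eigenvalue at every point.*

The next proposition is a pseudoconcavity statement in the spirit of Andreotti and Grauert. For smooth boundary, compare [HP].

**Proposition 4.** *Let $\overline U$ be an irreducible normal $\mathbb Q$-factorial projective variety of dimension at least $2$. Let $E\neq0$ be an effective $\mathbb Q$-divisor and put $U=\overline U\setminus\operatorname{Supp}E$. Suppose that $E|_D$ is not pseudoeffective for every component $D$ of $E$. Then conclusions 1 and 2 of Theorem 2 hold for $U$.*

*Proof.* **Reduction to normal crossings.** Let $\pi:Y\to\overline U$ be a projective log resolution. There is an effective exceptional divisor $G$ with $-G$ relatively ample [KM, Lemma 2.62]. Write $G=G_1+G_2$, where $G_1$ consists of the components lying over $E$. Put $E'=\pi^*E+\varepsilon G_1$ with $\varepsilon>0$ small and rational.

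On the strict transform of a component of $E$, the class $E'$ is not pseudoeffective, because the pseudoeffective cone is closed. An exceptional component of $E'$ is covered by contracted curves $B\not\subset G_2$, and
$$E'\cdot B=\varepsilon(G-G_2)\cdot B<0.$$
So $E'$ is not pseudoeffective there either.

We work on $Y$ and write $E'=\sum e_iD_i$. Its support has simple normal crossings.

**An exhaustion function.** Choose Hermitian metrics such that $t_i=-\log\|s_i\|\ge1$, where $s_i$ is the section defining $D_i$. Put $\rho=\sum e_it_i$. Choose a rational $\delta$ with $0<\delta<\min e_i$, so small that no $(E'-\delta D_i)|_{D_i}$ is pseudoeffective.

By Yang's theorem there are smooth functions $\varphi_i$ on $Y$ with the following property. The Levi form of
$$f_i=\rho-\delta t_i+\varphi_i,$$
which extends smoothly to $Y$, has a negative direction tangent to $D_i$ at every point of $D_i$. For $i\ne j$ put
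$$f_{ij}=\rho-\tfrac34\delta\sqrt{t_i^2+t_j^2}.$$
Let $f$ be the minimum of all the $f_i$ and $f_{ij}$. It is a continuous exhaustion of $\pi^{-1}(U)$.

**Claim.** *There is $r_0$ such that every point $p$ with $f(p)>r_0$ is the centre of a holomorphic disc on which $f<f(p)$ away from the centre.*

Let $F$ be one of the functions attaining the minimum at $p$. It suffices to show that $\partial F(p)\ne0$ and that the Levi form of $F$ is negative on some $\xi\in\ker\partial F(p)$. Indeed, one then takes the disc $\zeta\mapsto p+\zeta\xi+\zeta^2\eta$, with $\eta$ chosen to cancel the $\zeta^2$ term in the Taylor series of $F$.

By compactness, it is enough to check this eventually along a sequence $p\to p_\infty\in\operatorname{Supp}E'$ with $F$ fixed. Use coordinates at $p_\infty$ in which each $D_j$ through $p_\infty$ is $\{z_j=0\}$. Put $t=\max t_j$, so that $t\to\infty$.

*Case $F=f_i$.* The inequalities $f_i\le f_{ij}$ give $t_j\le0.9\,t_i+O(1)$ for all $j\ne i$. Hence $t_i\to\infty$ and $p_\infty\in D_i$. Let $\xi_0\in T_{p_\infty}D_i$ be a negative direction, extended with constant coefficients. Then
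$$\partial F(\xi_0)=O(e^{0.9t_i}),\qquad|\partial F(\partial_{z_i})|\asymp e^{t_i}.$$
So $\ker\partial F$ contains a vector $\xi_0+o(1)\partial_{z_i}$. The Levi form is eventually negative on it.

*Case $F=f_{ij}$.* Put $N=(t_i^2+t_j^2)^{1/2}$. The inequalities $f_{ij}\le f_l$ give $\frac34N\ge t-O(1)$. Hence eventually $t_i,t_j\ge0.8\,t$.

Consider vectors $\xi=az_i\partial_{z_i}+bz_j\partial_{z_j}$ with $|a|^2+|b|^2=1$. They satisfy $|\xi|=O(e^{-0.8t})$ and
$$\partial F(\xi)=-\tfrac12(c_ia+c_jb)+O(|\xi|),\qquad c_l=e_l-\tfrac34\delta\,t_l/N\in[e_l/4,\,e_l].$$
Thus $\partial F\ne0$. Choose $(a,b)$ with $\partial F(\xi)=0$. Since $c_i,c_j$ are positive and bounded away from zero, $|t_ja-t_ib|\ge ct$ for a constant $c>0$. The Levi form on $\xi$ is
$$-\tfrac34\delta\,\frac{|t_j\,\partial t_i(\xi)-t_i\,\partial t_j(\xi)|^2}{N^3}+O(|\xi|^2)\le-\frac{c'}t+O(e^{-1.6t})$$
with $c'>0$. This is eventually negative, and the claim follows.

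**Conclusion.** Put $K_r=\{f\le r\}$, and enlarge $r_0$ so that $K_{r_0}\neq\emptyset$. Let $r>r_0$ and let $u$ be psh near $K_r$. Among the points where $u|_{K_r}$ is maximal, choose $p$ with $f(p)$ minimal.

If $f(p)>r_0$, the disc of the claim lies in $K_r$, and $u$ is constant on it by the maximum principle. This contradicts the choice of $p$. So $p\in K_{r_0}$. In particular $p$ is interior to $K_r$, and $u$ is constant near $p$.

Every neighbourhood of $K_{r_0}$ contains some $K_r$ with $r>r_0$. So every psh function near $K=\pi(K_{r_0})$ is constant on a nonempty open set, which proves conclusion 2. If $u$ is globally defined, letting $r\to\infty$ shows that it attains a global maximum. This proves conclusion 1. ∎

## 5. The vertical boundary

In Sections 5 and 6, $\mu$ is holomorphic and $g$ is large.

Call $\Gamma$ *good* if its top level is a single vertex, of genus at least $g-1$, whose differential has a simple zero. Define
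$$E=D_h+\sum_\Gamma e_\Gamma\ell_\Gamma D_\Gamma,\qquad e_\Gamma=\begin{cases}21&\text{if $\Gamma$ is good,}\\12g+1&\text{otherwise.}\end{cases}$$

Write $\Lambda$ for the sum of the nonnegative Lyapunov exponents of the Hodge bundle. We use three known facts.

* **(T1)** On a Teichmüller curve, $\deg L>0$ and $\Lambda=\deg\lambda/\deg L$. This number is at most the genus. The degenerations at the cusps are horizontal [EKZ], [CM].
* **(T2)** For the Masur–Veech measure on a connected stratum of signature $\nu$, we have $12\Lambda-\kappa_\nu=4\pi^2c_{\rm area}$ [EKZ, Theorem 1]. Moreover $c_{\rm area}\to1/2$ as the genus tends to infinity, uniformly over connected strata [Ag].
* **(T3)** A connected stratum has countably many proper affine invariant submanifolds. Suppose that each of them contains only finitely many terms of a sequence of Teichmüller curves. Then the sequence equidistributes [EMM], and its Lyapunov exponents converge to those of the stratum [BEW].

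A stratum of large genus with a simple zero is connected once the labels are forgotten [KZ]. Square-tiled surfaces are dense, and proper affine invariant submanifolds are closed and nowhere dense. So every nonempty open set contains square-tiled surfaces generating a sequence as in (T3). Since $2\pi^2<20$, the square-tiled surfaces with
$$12\Lambda-\kappa_\nu<20\tag{6}$$
are dense in such a stratum. This remains true after adding regular marked points.

**Proposition 5.** *For large $g$, the class $E$ is not pseudoeffective on any component of any $D_\Gamma$.*

*Proof.* Suppose that it is pseudoeffective on some component. Fix a very general lower level, and let $F$ be the closure of a component of the locus with that lower level. Then $E|_F$ is pseudoeffective. The map $F\to\mathbb P\mathbb F$ is generically finite onto its image, so $A|_F$ is big. Hence the restriction of
$$E+\frac{A}{2g-1+n}$$
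to $F$ is big, and so it is $\mathbb Q$-effective.

Take a point of $F$ at which all top components are square-tiled, with their marked points at rational positions. Let $\mathrm{SL}_2(\mathbb R)$ act simultaneously on the top components. The closure of the orbit is a complete curve $B\subset F$. At a cusp the horizontal saddle connections of all top components keep comparable lengths, so no new level appears. Thus $B$ meets no other vertical divisor.

Applying (1) to a zero on the fixed lower level gives $\ell_\Gamma D_\Gamma\cdot B=-L\cdot B$. By (3) and (T1),
$$E\cdot B=\Big(12\sum_{v\text{ on top}}\Lambda_v-\kappa_\Gamma^\top-e_\Gamma\Big)\,L\cdot B.$$
If $\Gamma$ is not good, this is at most $-L\cdot B$, because $\sum\Lambda_v\le g$ and $\kappa_\Gamma^\top\ge0$. If $\Gamma$ is good, the same bound holds for a dense set of curves $B$, by (6).

By (2), $A\cdot B\le(2g-2+n)L\cdot B$. So the $\mathbb Q$-effective class above is negative on a Zariski dense set of curves in $F$. This is impossible. ∎

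## 6. The horizontal boundary

Put $h=g-1$. Let $\widetilde D$ be the normalization of a component of $D_h$. Pass to a double cover if necessary, so that the two branches $x,y$ of the distinguished node are ordered.

The *vertical divisors of $\widetilde D$* are the components $S$ of the preimages of the $D_\Gamma$. They inherit the numbers $\ell_S,e_S,\kappa_S^\perp$ and the property of being good. Two kinds will occur.

* $S$ is a *pole divisor* if the distinguished node is on the lower level.
* $S$ is a *collision divisor* if its top level is one vertex of genus $h$ carrying the horizontal loop, and all its lower vertices are rational tails.

The top signature of a collision divisor is $(\nu,-1,-1)$, where $\nu$ is obtained from $\mu$ by merging entries. We have $\kappa_S^\perp=\kappa_\mu-\kappa_\nu$, and we put $r(S)=\sum_i(\nu_i-1)$.

A *collision locus* is either a collision divisor or $\widetilde D$ itself. For $\widetilde D$ we take $\nu=\mu$ and $\kappa^\perp=0$.

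**Lemma 6.** *Let $S$ be a collision locus with $r=r(S)\le h-3$, and put $k=h-r$. Fix countably many proper closed subsets of $S$. Then there is a smooth projective variety $W$ of dimension $k+1$ and a morphism $f:W\to S$, whose image lies in none of these subsets, such that $H=-f^*L$ is nef and the following hold. Write*
$$\langle M\rangle=f^*M\cdot H^k,\qquad\Psi=-\langle D_h\rangle,\qquad b=-\langle L\rangle,\qquad N_{S'}=\ell_{S'}\langle S'\rangle.$$

**(a)** *We have $\langle\lambda\rangle=0$, $\Psi>0$ and $0\le b\le\dfrac r{2h-2}\Psi$.*

**(b)** *Let $S'\ne S$ be a vertical divisor with $N_{S'}\ne0$. Then $N_{S'}>0$ and $S'$ is good. It is either a pole divisor, or a collision divisor obtained by further merging entries of $\nu$, so that $r(S')>r$.*

**(c)** *Let $\sum_{\rm pole}$ and $\sum_{\rm coll}$ denote sums over the two kinds of divisors in (b). Then $\sum_{\rm pole}N_{S'}=b$. If $S\ne\widetilde D$, then $N_S=-\sum_{\rm coll}N_{S'}$.*

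*Proof.* **Step 1: a family on a fixed curve.** The signature $\nu$ has $s=2h-r=h+k$ entries. Let $X$ be a very general curve of genus $h$. Consider the tuples $(x,y,p_1,\dots,p_s)$ with $x\ne y$ and
$$\sum\nu_ip_i\sim K_X+x+y.\tag{7}$$

Suppose that exactly $j$ of the $p_i$ are distinct. If none of them equals $x$ or $y$, the corresponding projectivized stratum has dimension $2h+j-1$. Its fibre over $X$ therefore has dimension at most $j-h+2$. Otherwise the residue theorem shows that the differential is holomorphic and that both $x$ and $y$ occur among the $p_i$. The stratum then has dimension $2h+j-2$, and the fibre has dimension at most $j-h+1$.

The difference map $X^2\to\operatorname{Jac}X$ contracts the diagonal $\Delta$. Let $T\subset X^2$ be the preimage of a very general hyperplane section. It is a smooth complete curve disjoint from $\Delta$; this is the classical source of such curves.

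Let $Z\subset T\times X^s$ be the subscheme defined by (7). Cutting by $T$ lowers each dimension bound above by one. On the other hand, $Z$ is locally defined by $h$ equations. It follows that:

* $Z$ has pure dimension $k+1$.
* At the generic point of each component of $Z$, the $s+2$ points are distinct.
* At the generic point of any $k$-dimensional subvariety of $Z$, at least $s-1$ of the $p_i$ are distinct.

The same count shows that, for very general $X$ and $T$, no component of $Z$ maps into any of countably many given nowhere dense closed subvarieties of $\mathcal P(\nu,-1,-1)$.

**Step 2: intersection numbers.** Let $\mathcal V$ be the bundle on $T$ with fibres $H^0(K_X+x+y)$. The residue at $x$ gives an exact sequence
$$0\to H^0(K_X)\otimes\mathcal O_T\to\mathcal V\to\mathcal O_T\to0.$$
So $c_1(\mathcal V)=0$ and $\mathcal V^*$ is nef. On $Z_{\rm red}$, the differentials given by (7) form a line subbundle $\mathcal L\subset\mathcal V$. Hence $H=-c_1(\mathcal L)$ is nef.

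Let $\xi_i$ be the class of $\{p_i=\mathrm{pt}\}$ and put $H'=\sum\nu_i\xi_i$. Let $F$ be the class of $\{x=\mathrm{pt}\}+\{y=\mathrm{pt}\}$, and let $d>0$ be its degree on $T$. On $Z_{\rm red}\times X$, the bundle $K_X(x+y-\sum\nu_ip_i)$ is the pullback of $\mathcal L$. Restricting to a point of $X$ gives $H\equiv H'-F$. Also $\xi_i^2=F^2=0$ on $T\times X^s$.

We now compute as in de Jonquières' formula. For a set of indices $I$, put $\nu_I=\prod_{i\in I}\nu_i$ and consider the map
$$X^I\to\operatorname{Jac}X,\qquad(p_i)\mapsto\sum\nu_ip_i.$$
By Poincaré's formula it has degree $h!\,\nu_I^2$ if $|I|=h$. If $|I|=h-1$, it pushes the fundamental class to $(h-1)!\,\nu_I^2\,\Theta$. The pullback of $\Theta$ under $(x,y)\mapsto x+y$ is $(h+1)F-\Delta$, which has degree $(h+1)d$ on $T$.

Let $\sigma_j$ be the elementary symmetric functions of $\nu$. Expanding the powers of $H'$ gives
$$H'^kF\cdot[Z]=k!\,h!\,d\,\sigma_s\sigma_h,$$
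$$H'^{k+1}\cdot[Z]=(k+1)!\,(h-1)!\,(h+1)\,d\,\sigma_s\sigma_{h-1}.$$
Since all $\nu_i\ge1$,
$$h\sigma_h=\sum_{|I|=h-1}\nu_I\sum_{i\notin I}\nu_i\ge(k+1)\sigma_{h-1}.$$
Therefore
$$\frac{H^{k+1}\cdot[Z]}{H^kF\cdot[Z]}=\frac{(k+1)(h+1)\sigma_{h-1}}{h\sigma_h}-(k+1)\le h-k=r.$$
As $H$ and $F$ are nef, some component $Z_0$ of $Z$ satisfies
$$H^kF\cdot Z_0>0,\qquad H^{k+1}\cdot Z_0\le r\,H^kF\cdot Z_0.\tag{8}$$

**Step 3: the map to $S$.** At least $s-r\ge6$ entries of $\nu$ equal $1$. By [Bo], $\mathcal P(\nu,-1,-1)$ is therefore connected once the labels are forgotten. Relabelling preserves (8), so we may assume that $Z_0$ maps to the component that occurs as the top level of $S$.

If $S\ne\widetilde D$, attach a fixed, very general lower level. After passing to a smooth projective variety $W$ generically finite over $Z_0$, we obtain a morphism $f:W\to S$. Its image meets the open stratum of $S$ and lies in none of the prescribed subsets.

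Every curve in this family, normalized at the distinguished node, is $X$ with rational trees attached. Since $x\ne y$ on $X$, no tree contains both $x$ and $y$. So every other node cuts off a rational subtree that contains at least one zero and at most one simple pole. The differential therefore has order at least $0$ on the side of that node facing $X$.

Consequently there is no second horizontal node, $X$ is the only top vertex, and levels decrease along each tree.

**Step 4: proof of (a).** After forgetting the marked points, the stable curves are $X/(x\sim y)$. Hence $f^*\mathbb E=\mathcal V$. The subbundles $f^*L$ and $\mathcal L$ agree generically, so they agree everywhere. This gives $\langle\lambda\rangle=0$ and $b=H^{k+1}\ge0$.

Since there is no second horizontal node, $f^*D_h=-\psi_x-\psi_y$. Contracting the trees shows that $\psi_x-x^*K_X$ and $\psi_y-y^*K_X$ are effective. Thus
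$$\Psi\ge(2h-2)F\cdot H^k>0.$$
Now (8) gives (a).

**Step 5: proof of (b).** A vertical divisor $S'\ne S$ meeting $f(W)$ corresponds to a passage between two levels of a curve described in Step 3. This passage lies above the one defining $S$, if $S\ne\widetilde D$. The part of the curve above it is connected and contains $X$.

If the distinguished node lies below the passage, $S'$ is a pole divisor. Otherwise $S'$ is a collision divisor in which further zeros have merged. In both cases the top level of the corresponding $\Gamma$ is one vertex of genus at least $g-1$.

The divisor $f^*S'$ is effective, so $N_{S'}\ge0$. If $N_{S'}>0$, some component of $f^*S'$ has $k$-dimensional image in $Z_0$. By Step 1, at its generic point at most four of the $p_i$ coincide with another $p_j$, with $x$, or with $y$. So a simple zero remains on $X$, and $S'$ is good.

**Step 6: proof of (c).** The residue at $x$ is a section of $L^{-1}$ on $\widetilde D$. It vanishes exactly along the pole divisors, with multiplicities $\ell_{S'}$. This gives $\sum_{\rm pole}N_{S'}=b$.

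If $S\ne\widetilde D$, take a marked zero $i$ on one of the fixed tails. Then $\langle\psi_i\rangle=0$, and $i$ lies below every level passage that occurs along $W$. So (1) gives
$$0=-b+N_S+\sum_{\rm coll}N_{S'}+\sum_{\rm pole}N_{S'}.$$
This proves (c). ∎

**Proposition 7.** *Put $r_0=\sum(m_i-1)$. If $g\ge21\,e^{252}(1+2r_0)$, then $E|_{\widetilde D}$ is not pseudoeffective.*

*Proof.* Suppose that it is, and fix an ample class $A'$ on $\widetilde D$. For each rational $\varepsilon>0$, choose an effective $\mathbb Q$-divisor in the class $E+\varepsilon A'$ and remove its vertical components. What remains is an effective divisor
$$R_\varepsilon\equiv D_h+\sum_Sa_S\ell_SS+\varepsilon A',\qquad a_S\le e_S,$$
which contains no vertical divisor. The numbers $a_S$ depend on $\varepsilon$. Put $a_{\widetilde D}=0$.

For each of the finitely many collision loci $S$ with $r(S)\le(h-1)/42$, apply Lemma 6 so that $f(W)$ lies in none of the countably many $R_\varepsilon$. Then fix $\varepsilon$ so small that $\varepsilon\langle A'\rangle\le\Psi/4$ for all these loci.

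Consider one such locus $S$, and write $r=r(S)$. As $H$ is nef, $\langle R_\varepsilon\rangle\ge0$. By (b) and (c),
$$0\le-\Psi+\sum_{\rm coll}(a_{S'}-a_S)N_{S'}+21b+\Psi/4.$$
By (a), $21b\le\Psi/4$. Hence
$$\sum_{\rm coll}(a_{S'}-a_S)N_{S'}\ge\Psi/2.\tag{9}$$

Next apply $\langle\cdot\rangle$ to (3):
$$0=-\kappa_\mu b-\Psi+\sum_{\rm coll}(\kappa_{S'}^\perp-\kappa_S^\perp)N_{S'}+\sum_{\rm pole}\kappa_{S'}^\perp N_{S'}.$$
The last sum is nonnegative. Also $\kappa_\mu b\le3hb\le2r\Psi$ by (a), and $\kappa_{S'}^\perp-\kappa_S^\perp\ge(r(S')-r)/3$ by (4). Hence
$$\sum_{\rm coll}(r(S')-r)N_{S'}\le3(1+2r)\Psi.\tag{10}$$

By (9) and (10), there is a good collision divisor $S'$ with $r(S')>r$ and
$$a_{S'}-a_S\ge\frac{r(S')-r}{6(1+2r)}\ge\frac1{12}\log\frac{1+2r(S')}{1+2r}.$$

Start at $S=\widetilde D$ and repeat this step until $r$ exceeds $(h-1)/42$. We reach a good divisor $S_*$ with $1+2r(S_*)>g/21$. Summing the increments gives
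$$21\ge a_{S_*}>\frac1{12}\log\frac g{21(1+2r_0)}\ge21,$$
a contradiction. ∎

**Proof of Theorem 2.** Choose $C$ so large that Propositions 5 and 7 apply. The coarse space of the closure of $U$ in $\overline{\mathcal P}$ is projective and has quotient singularities, so it is normal and $\mathbb Q$-factorial. The divisor $E$ descends to an effective $\mathbb Q$-divisor whose support is the whole boundary.

Pseudoeffectivity is preserved by surjective pullback. So $E$ is not pseudoeffective on any boundary component of the coarse space. Proposition 4 finishes the proof. ∎

## 7. Proof of Theorem 3

Fix $\gamma\ge3$ such that Theorem 2 applies to the principal stratum of genus $\gamma$. Put $s=2\gamma-2$. Let $U$ be a component of $\mathcal P(1^s)$, and let $K\subset U$ be the compact set of Theorem 2. We prove Theorem 3 with $g_1=3\gamma-2$.

The plan is to turn a psh exhaustion in genus $g$ into a substitute, near $K$, for the polar size function of [CT].

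**Step 1: gluing.** Let $\mathcal P(\mu)$ be a nonempty stratum of genus $g\ge g_1$. Gendron and Tahar [GT] proved that, in any meromorphic stratum of positive genus, every tuple of residues that sums to zero and is nonzero at the simple poles is realized.

So there is a connected $(Y,\eta)$ of genus $g-3\gamma+3$ and signature $(\mu,-3,\dots,-3)$, with zero residue at each of the $s$ added triple poles. For $R$ large, these poles have disjoint neighbourhoods $\{|w_j|>R\}$ on which $\eta=w_j\,dw_j$.

Let $\operatorname{sys}$ be the length of the shortest saddle connection. Let $\Omega$ be the space of differentials $(X,\omega)$ with $[\omega]\in U$ and $\operatorname{sys}(\omega)>5R^2$. It is connected.

At the $j$-th zero of $\omega$ there is a coordinate $z_j$, unique up to sign, with $\omega=z_j\,dz_j$. The discs $\{|z_j|<2R\}$ have flat radius $2R^2$, so they are embedded and disjoint. Glue
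$$X\setminus\bigcup_j\{|z_j|\le R\}\qquad\text{to}\qquad Y\setminus\bigcup_j\{|w_j|\ge2R\}$$
by $z_j=w_j$. The result has genus $g$ and carries a differential of type $\mu$.

This defines a holomorphic map $\Phi:\widetilde\Omega\to\mathcal P(\mu)$, where $\widetilde\Omega\to\Omega$ is the finite cover given by the choices of signs.

**Step 2: no component meeting the image of $\Phi$ has a continuous psh exhaustion.** Let $\Omega_1$ be a component of $\widetilde\Omega$. Suppose that $u$ is such an exhaustion on the component containing $\Phi(\Omega_1)$. For $\omega\in\Omega$ put
$$v(\omega)=\max\{u(\Phi(\tilde\omega)):\ \tilde\omega\in\Omega_1\text{ lies over }e^{i\theta}\omega\text{ for some }\theta\}.$$
This function is continuous, psh and rotation invariant. So $v(t\omega)$ is convex in $\log t$.

As $t\to\infty$, the surface glued from $t\omega$ contains a nonseparating annulus whose modulus tends to infinity. It therefore leaves every compact subset of $\mathcal M_g$. Hence $v(t\omega)\to\infty$.

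Let $V$ be a relatively compact open neighbourhood of $K$, and choose
$$c>\max\{v(\omega):[\omega]\in\overline V,\ \operatorname{sys}(\omega)=10R^2\}.$$
Let $\omega$ be any differential with $[\omega]\in V$. By convexity there is a unique $\tau(\omega)>0$ with
$$\operatorname{sys}(\tau(\omega)\omega)>10R^2,\qquad v(\tau(\omega)\omega)=c.$$
In the range $\operatorname{sys}(t\omega)\ge10R^2$, the number $v(t\omega)-c$ has the sign of $t-\tau(\omega)$. So $\mathcal S=1/\tau$ is continuous, and $\mathcal S(a\omega)=|a|\,\mathcal S(\omega)$ for $a\in\mathbb C^*$.

We claim that $\log\mathcal S$ is psh. Let $\omega_\zeta$ be a holomorphic family over a closed disc, and let $P$ be a polynomial. Suppose that $\log\mathcal S(\omega_\zeta)+\operatorname{Re}P(\zeta)$ attains its maximum at an interior point $\zeta_0$. Adding a constant to $P$, assume that the maximum is $0$.

Then $|e^{P(\zeta)}|\le\tau(\omega_\zeta)$, with equality at $\zeta_0$. Near $\zeta_0$, the subharmonic function $v(e^{P(\zeta)}\omega_\zeta)$ is thus at most $c$, and it equals $c$ at $\zeta_0$. So it is identically $c$ there, and $|e^{P(\zeta)}|=\tau(\omega_\zeta)$ near $\zeta_0$.

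The set of interior maximum points is therefore open and closed. Hence $\log\mathcal S(\omega_\zeta)+\operatorname{Re}P$ satisfies the maximum principle for every $P$. This proves the claim.

Now argue as in [CT]. Mondello's function $\ell^{-2}$ is homogeneous of degree $-2$, and its logarithm is strictly psh transversally to the $\mathbb C^*$-orbits ([Mo, Lemma 3.15]; see [CT, Proposition 2.1]). So
$$2\log\mathcal S+\log\ell^{-2}$$
is a strictly psh function on $V$. This contradicts Theorem 2.

**Step 3: every non-hyperelliptic component is reached.** Up to finite covers, a hyperelliptic component is a space $\mathcal M_{0,N}$, so it is affine. By Step 2, the image of $\Phi$ meets only non-hyperelliptic components.

By [KZ] and [Bo], up to relabelling there is either one non-hyperelliptic component, or there are two. In the second case they are distinguished by the parity
$$\sum_i(\operatorname{ind}\alpha_i+1)(\operatorname{ind}\beta_i+1)\pmod 2,$$
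computed on a geometric symplectic basis $(\alpha_i,\beta_i)$. When the poles are exactly two simple poles, one first glues the two infinite cylinders together.

It remains to reach both parities. Take $\alpha_1=\{|z_1|=3R/2\}$, which is nonseparating and has index $2$. Complete it to a basis in which only $\beta_1$ crosses $\alpha_1$.

Replacing $z_1$ by $-z_1$ cuts the surface along $\alpha_1$ and reglues it with a half-turn. Closing up $\beta_1$ with half of $\alpha_1$ changes its index by $\pm1$, and the other indices are unchanged. Since $\operatorname{ind}\alpha_1+1$ is odd, the parity changes.

So, up to relabelling, $\Phi$ reaches every non-hyperelliptic component. Affine varieties are Stein, and Stein spaces have continuous psh exhaustions. The equivalences in Theorem 3 follow. ∎

## References

- [Ag] A. Aggarwal, *Large genus asymptotics for Siegel–Veech constants*, Geom. Funct. Anal. 29 (2019).
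- [BCGGM] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *The moduli space of multi-scale differentials*, arXiv:1910.13492.
- [BEW] C. Bonatti, A. Eskin, A. Wilkinson, *Projective cocycles over SL(2,ℝ) actions: measures invariant under the upper triangular group*, Astérisque 415 (2020).
- [Bo] C. Boissy, *Connected components of the strata of the moduli space of meromorphic differentials*, Comment. Math. Helv. 90 (2015).
- [Ch19] D. Chen, *Affine geometry of strata of differentials*, arXiv:1706.01142.
- [Ch24] D. Chen, *Nonvarying, affine, and extremal geometry of strata of differentials*, arXiv:2209.05539.
- [CCM] D. Chen, M. Costantini, M. Möller, *On the Kodaira dimension of moduli spaces of Abelian differentials*, arXiv:2204.11943.
- [CM] D. Chen, M. Möller, *Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus*, Geom. Topol. 16 (2012).
- [CT] D. Chen, G. Tahar, *Complete subvarieties in the projectivized strata of meromorphic differentials*, arXiv:2511.07102.
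- [CY] D. Chen, F. Yu, *An algebro-geometric perspective on the topology of moduli spaces of differentials*, arXiv:2601.13127.
- [Co] M. Cornalba, *On the projectivity of the moduli spaces of curves*, J. Algebraic Geom. 2 (1993).
- [CMZ] M. Costantini, M. Möller, J. Zachhuber, *The Chern classes and Euler characteristic of the moduli spaces of Abelian differentials*, Forum Math. Pi 10 (2022).
- [EKZ] A. Eskin, M. Kontsevich, A. Zorich, *Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichmüller geodesic flow*, Publ. Math. IHÉS 120 (2014).
- [EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the SL(2,ℝ) action on moduli space*, Ann. of Math. 182 (2015).
- [GT] Q. Gendron, G. Tahar, *Différentielles abéliennes à singularités prescrites*, J. Éc. polytech. Math. 8 (2021).
- [HP] A. Höring, T. Peternell, *Stein complements in compact Kähler manifolds*, Math. Ann. (2024).
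- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.
- [KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).
- [Mo] G. Mondello, *On the cohomological dimension of the moduli space of Riemann surfaces*, arXiv:1405.2608.
- [Mu] S. Mullane, *Semipositivity and complete subvarieties of projectivised strata of holomorphic differentials*, arXiv:2610.41287.
- [Ya] X. Yang, *A partial converse to the Andreotti–Grauert theorem*, arXiv:1707.08006.
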